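\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\BI}{\mathrm{BI}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bs}{\mathbf{s}}

\newtheorem{thm}{Theorem}
\newtheorem{corintro}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title[Monodromy kernels of hypersurfaces]{Finite generation of the abelianized monodromy kernel for odd-dimensional hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Discriminant complement, monodromy, vanishing cycle, braid group, bounded generation}
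\subjclass{14D05 (Primary); 14J70; 20F36; 20J05 (Secondary)}

\begin{document}

\begin{abstract}
Let $K$ be the kernel of the action on middle homology of the fundamental group of the space of smooth hypersurfaces of degree~$d$ and odd dimension~$n$. Carlson and Toledo showed that $K$ is a large group. We prove that $H_1(K;\Z)$ is nevertheless finitely generated once $d$ exceeds an explicit bound depending on~$n$. This includes smooth plane curves. The main step is to show that powers of symplectic transvections act locally finitely on the first homology of~$K$ over every field. The proof uses a system of meridians indexed by a discrete torus, the theorem of Luo and Watanabe on the kernel of the integral Burau representation, and Tavgen's bounded generation theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $U_{d,n}$ be the space of smooth hypersurfaces of degree~$d$ in~$\C\mathbb{P}^{n+1}$, and put $G=\pi_1(U_{d,n})$. Throughout the paper $n$ is odd; the case $n=1$ is that of plane curves. For $Y\in U_{d,n}$, the group $H=H_n(Y;\Z)$ is a unimodular symplectic lattice, and parallel transport defines the \textit{monodromy representation} $\rho\colon G\to\Sp(H)$. We write~$\Gamma$ for its image and~$K$ for its kernel:
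\begin{equation}\label{eq_ses}
1\longrightarrow K\longrightarrow G\stackrel{\rho}{\longrightarrow}\Gamma\longrightarrow 1.
\end{equation}

Two of these three groups are well understood. Beauville~\cite{Bea86} proved that $\Gamma$ is either $\Sp(H)$ or the stabilizer of a quadratic form modulo~$2$, and L\"onne~\cite{Lon09} found a finite presentation of~$G$. The known results on~$K$ bound it from below. Carlson and Toledo~\cite{CaTo99} proved that for $d\ge3$ and $(d,n)\ne(3,1)$ it has a Zariski dense representation in a noncompact semisimple Lie group. For plane curves, the smaller kernel of the monodromy with values in the mapping class group was studied by Kuno~\cite{Kun08}, Harris~\cite{Har19}, and Salter~\cite{Sal24}. Harris showed that for quartics its abelianization has infinite rank.

The basic question in the other direction is whether $K$, or at least its abelianization, is finitely generated. For the Torelli group of a surface the corresponding question was answered by Johnson~\cite{Joh83}. The closest recent results are those of Gaifullin~\cite{Gai26a,Gai26b} on the higher homology of Torelli groups, and of Luo and Watanabe~\cite{LuWa26} on the abelianization of the hyperelliptic Torelli group. For hypersurfaces of large degree, as far as we know, even the finite-dimensionality of $H_1(K;\Q)$ has been open. We settle the question about the abelianization in every odd dimension and all large degrees.

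\begin{thm}\label{thm_main}
Let $n$ be odd, let $p$ be the $(n+1)$st prime greater than~$25$, and let $d\ge100p$. Then the group $H_1(K;\Z)$ is finitely generated.
\end{thm}

For plane curves the bound reads $d\ge3100$. We have not tried to optimize it. From now on $d$ and~$n$ are as in Theorem~\ref{thm_main}.

\begin{corintro}
\textnormal{(1)} Every nilpotent quotient of~$K$ is finitely generated.

\textnormal{(2)} The first Betti numbers of the finite-index subgroups of~$G$ containing~$K$ are bounded. In particular, this holds for the covers of~$U_{d,n}$ given by level structures on~$H$.

\textnormal{(3)} We have $H^1(G;V)=0$ for all but finitely many irreducible finite-dimensional complex representations~$V$ of\/~$\Gamma$.
\end{corintro}

\begin{proof}
A nilpotent group with finitely generated abelianization is finitely generated, which gives~(1). If $\Gamma'\le\Gamma$ has finite index and $V$ is a finite-dimensional complex representation of~$\Gamma'$, then $H^1(\Gamma';V)=0$; see~\cite[Chapter~IX]{Mar91}. Hence $H^1(\rho^{-1}(\Gamma');V)$ embeds in $\mathrm{Hom}_{\Gamma'}(H_1(K;\C),V)$. This gives~(2) and~(3).
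\end{proof}

\subsection{Local finiteness of transvections}
For $x\in H$, let $t_x$ be the transvection $z\mapsto z+(z\cdot x)x$. The group~$\Gamma$ contains the level~$2$ congruence subgroup, and hence all elements~$t_x^2$. It acts on the homology of~$K$ by~\eqref{eq_ses}.

We say that an operator~$X$ on a vector space over a field~$\F$ is \textit{algebraic on a vector}~$\mu$ if $f(X)\mu=0$ for some nonzero $f\in\F[t]$. It is \textit{locally finite} if it is algebraic on every vector. Most of the paper is devoted to the following statement.

\begin{thm}\label{thm_lf}
For every field~$\F$ and every $x\in H$, the operator $t_x^8$ on $H_1(K;\F)$ is locally finite.
\end{thm}

To pass from Theorem~\ref{thm_lf} to Theorem~\ref{thm_main} we use Tavgen's theorem~\cite{Tav91} in the form given in~\cite[Section~5]{Gai26a}: if $H$ has rank at least~$4$, then
\begin{equation}\label{eq_Tavgen}
\Sp(H)=\langle t_{x_1}\rangle\cdots\langle t_{x_s}\rangle
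\end{equation}
for some $x_1,\ldots,x_s\in H$. The idea of combining~\eqref{eq_Tavgen} with polynomial relations for transvections is due to Gaifullin~\cite{Gai26a}, \cite[Proposition~1.3]{Gai26b}. We need the following version of his criterion.

\begin{propos}\label{propos_criterion}
Let $M$ be a finitely generated $\Z[\Gamma]$-module. Suppose that $t_x^8$ is locally finite on $M\otimes\F$ for all $x\in H$ and all fields~$\F$. Then $M$ is finitely generated as an abelian group.
\end{propos}

Since $G$ is finitely generated and $\Gamma$ is finitely presented, $H_1(K;\Z)$ is a finitely generated $\Z[\Gamma]$-module. So Theorem~\ref{thm_main} follows from Theorem~\ref{thm_lf} and Proposition~\ref{propos_criterion}.

\subsection{Braid subgroups}
For Torelli groups, statements like Theorem~\ref{thm_lf} are proved by means of curve complexes and Birman exact sequences. We have neither for~$G$. Instead we use the braid subgroups of~$G$ generated by chains of vanishing cycles. Let $\BI_r$ be the kernel of the unreduced Burau representation of the braid group~$\Br_r$ at $t=-1$.

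\begin{theorem}[Luo--Watanabe {\cite[Corollary~3]{LuWa26}}]\label{theorem_LW}
The group $H_1(\BI_r;\Z)$ is finitely generated for $r\ge7$.
\end{theorem}

Our task is to combine the information given by different chains. Fix a vanishing cycle. Each chain through it supplies elements of~$G$ analogous to the point-pushing maps used in~\cite{LuWa26}. After a localization, these elements split a certain group extension, and we show that all the splittings so obtained coincide. This is a connectivity argument of the kind used by Church, Ershov, and Putman~\cite{CEP22}.

\subsection{Notation and conventions}
We choose the sign of the intersection form so that Picard--Lefschetz transformations are transvections~$t_x$. For orthogonal $x,y\in H$, put
$$
E(x,y)(z)=z+(z\cdot x)y+(z\cdot y)x .
$$
Then $E(x,y)=E(y,x)$, and for $y,y'\in x^{\perp}$ we have
\begin{equation}\label{eq_E}
t_{x+y}=t_xt_yE(x,y),\qquad E(x,y)E(x,y')=E(x,y+y')\,t_x^{\,y'\cdot y}.
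\end{equation}
A \textit{quadratic refinement} on a symplectic lattice~$L$ is a map $q\colon L\to\Z/2$ with $q(x+y)=q(x)+q(y)+x\cdot y$. Its stabilizer is denoted by $\Sp(L,q)$. A path or cycle in a graph is \textit{induced} if no further edges join its vertices. For $\kappa\in K$, we write $[\kappa]$ for its class in first homology.

\subsection{Outline of the paper}
Proposition~\ref{propos_criterion} is proved in Section~\ref{section_criterion}. In Section~\ref{section_meridians} we construct generators of~$G$ indexed by the vertices of a graph on a discrete torus. In Sections~\ref{section_boxes} and~\ref{section_normal} we show that $K$ is normally generated by elements that can be written without the generators in or next to one of five small boxes. Section~\ref{section_arms} contains a combinatorial lemma on paths leaving such a box. Section~\ref{section_pushes} is the core of the paper: there we prove a local finiteness property for the classes of these normal generators. Theorem~\ref{thm_lf} is deduced in Section~\ref{section_end}.

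\subsection{Some open questions}
Our argument concerns only the abelianization of~$K$, and it uses the fact that meridians act by transvections. It leaves the following questions open.

\begin{problem}
(1) Is the group~$K$ itself finitely generated for large~$d$?

(2) Does Theorem~\ref{thm_main} have an analogue for even~$n$?

(3) Compute the $\Gamma$-module $H_1(K;\Q)$.
\end{problem}

\section{Proof of the finite generation criterion}\label{section_criterion}

\begin{proof}[Proof of Proposition~\ref{propos_criterion}]
Let $M'$ be the $\Z[\Sp(H)]$-module induced from~$M$. It is finitely generated and contains~$M$. The element $t_x^8$ preserves each summand $g\otimes M$ and acts on it as $t_{g^{-1}x}^8$ acts on~$M$. So every~$t_x$ is locally finite on $M'\otimes\F$.

Start with the span of a finite generating set of $M'\otimes\F$, and take its span under $\langle t_{x_s}\rangle$, then under $\langle t_{x_{s-1}}\rangle$, and so on. Each step gives a finite-dimensional space. By~\eqref{eq_Tavgen}, the last space is $M'\otimes\F$. Thus $M'\otimes\F$ is finite-dimensional for every~$\F$.

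By~\eqref{eq_E}, the element $t_x^2$ is a commutator of two elements that commute with it. Taking determinants on its generalized eigenspaces in $M'\otimes\C$, we see that its eigenvalues are roots of unity. Let $M''$ be the torsion subgroup of~$M'$. Then $t_x$ satisfies on $M'/M''$ a monic integral polynomial with constant term~$\pm1$. The argument of the previous paragraph now works over~$\Z$, so $M'/M''$ is a finitely generated abelian group.

Since $\Sp(H)$ is finitely generated, it follows that $M'/M''$ is a finitely presented $\Z[\Sp(H)]$-module. Hence $M''$ is a finitely generated module, and so has bounded exponent. For each prime~$\ell$, the group $M''/\ell M''$ embeds in the finite group $M'/\ell M'$. Therefore $M''$ is finite.
\end{proof}

\section{A periodic system of meridians}\label{section_meridians}

Put $m=n+1$; this number is even. Let $A=(\Z/d)^m$ with standard basis $e_1,\ldots,e_m$, and put $e_0=-(e_1+\cdots+e_m)$. For $v\in A$ we denote its coordinates by $v_1,\ldots,v_m$ and put $v_0=0$. The differences $v_i-v_j$ identify $A$ with the quotient of $(\Z/d)^{m+1}$ by the diagonal, and in this description the indices $0,\ldots,m$ play symmetric roles.

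For $I\subseteq\{0,\ldots,m\}$, put $e_I=\sum_{i\in I}e_i$. We make $A$ into a graph: $v$ and~$w$ are \textit{adjacent} if $w-v=e_I$ for a proper nonempty subset~$I$. A \textit{line} is a coset of one of the subgroups $\langle e_i\rangle$, $0\le i\le m$. We write $u^v$ for the monomial corresponding to~$v$, put $u_i=u^{e_i}$, and set
$$
\Phi=(1-u_0)(1-u_1)\cdots(1-u_m).
$$

\begin{propos}\label{propos_meridians}
There are elements $T_v\in G$ and $\delta_v\in H$, indexed by $v\in A$, with the following properties.
\begin{enumerate}
\item The $T_v$ generate~$G$, the $\delta_v$ span~$H$, and $\rho(T_v)=t_{\delta_v}$.
\item If $v$ and~$w$ are adjacent, then $T_vT_wT_v=T_wT_vT_w$. Otherwise $T_vT_w=T_wT_v$.
\item Up to a sign independent of $v$ and~$w$, the number $\delta_v\cdot\delta_w$ is the coefficient of~$u^{w-v}$ in~$\Phi$. In particular, it is $\pm1$ if $v$ and~$w$ are adjacent and $0$ otherwise.
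\item The sum of the $\delta_v$ over any line is zero.
\end{enumerate}
\end{propos}

The classes~$\delta_v$ are Pham's vanishing cycles~\cite{Pha65}. For $v,w\in\{1,\ldots,d-1\}^m$, relations~(2) appear in L\"onne's presentation~\cite{Lon09}. We need a system that is invariant under all translations of~$A$, so we give a construction.

\begin{proof}
\textsl{Step 1: One variable.} Let $\CP$ be the space of monic polynomials of degree~$d$ in one variable with vanishing coefficient of~$x^{d-1}$. If $c\in\C$ lies to the right of all critical values of $f\in\CP$, then the roots of $f=c$ are labelled by~$\Z/d$ according to their cyclic order at infinity, continuously in $(f,c)$. A \textit{chord} is a two-element subset of~$\Z/d$. The chords $s_k=\{k,k+1\}$ are called \textit{sides}.

Suppose that the $d-1$ critical values of~$f$ have distinct \textit{heights}, that is, imaginary parts. When $c$ approaches one of them horizontally from the right, two roots collide. This assigns a chord to each critical value. We recall the classical description of this assignment; see~\cite{Loo74}. Listed by increasing height, the chords form a factorization of the $d$-cycle into $d-1$ transpositions. Every factorization occurs. The polynomials with a given factorization are parametrized by their critical values, which are arbitrary subject to the order of the heights. Interchanging two consecutive heights performs a Hurwitz move. We orient the labels so that $(s_{k+1},\ldots,s_{k+d-1})$ is a factorization for every~$k$.

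Let $\CP_s$ be the set of polynomials having a unique rightmost critical value, which is simple and has chord~$s$. This set is connected. Indeed, within~$\CP_s$ we can raise the rightmost value above all the others and then move the others freely. Their chords form a minimal factorization of a fixed permutation, and Hurwitz moves are transitive on such factorizations.
\smallskip

\textsl{Step 2: The meridians.} For $f_1,\ldots,f_m\in\CP$, put $f=f_1(x_1)+\cdots+f_m(x_m)$. The critical values of~$f$ are the sums of critical values of the~$f_i$. The projective closure of $\{f=c\}$ is smooth exactly when $c$ is not a critical value. The tuples $(f_1,\ldots,f_m,c)$ with $c$ to the right of all critical values form a contractible set, which we use as the base point.

Let $\bs=(\bs_1,\ldots,\bs_m)$ be a tuple of chords. Choose $f_i\in\CP_{\bs_i}$, and let $T(\bs)\in G$ be the loop in the $c$-line that comes horizontally from the right and encircles the rightmost critical value of~$f$. It is independent of the choices, since the sets $\CP_{\bs_i}$ are connected. Put $T_v=T(s_{v_1},\ldots,s_{v_m})$.

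We will use the following observation. Suppose that each~$f_i$ has a factorization containing~$\bs_i$, with corresponding critical value~$c_i$, and that no other critical value of~$f$ has the same height as $\sum c_i$. Then the horizontal loop around $\sum c_i$ represents $T(\bs)$. To see this, move the~$c_i$ to the right without changing any heights.

Take all $m$ factorizations to be $(s_1,\ldots,s_{d-1})$, with generic critical values. By the observation, the $T_v$ with $v\in\{1,\ldots,d-1\}^m$ come from a free basis of the fundamental group of the punctured $c$-line. This group surjects onto~$G$. Indeed, the generators in the main theorem of~\cite{Lon09} form a basis for such a line, and the tuples for which $f$ has $(d-1)^m$ distinct critical values form a connected set.

The vanishing cycle~$\delta_v$ of~$T_v$ is the join of the $0$-cycles given by the sides~$s_{v_i}$. Vanishing cycles span~$H$, since $n$ is odd. The Seifert form of the joins is the tensor product of the one-variable Seifert forms~\cite{Pha65,Gab73}, so up to sign it has generating function $\prod_{i=1}^m(1-u_i)$. Since $m$ is even, the intersection form has generating function
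$$
\pm\Bigl(\prod_{i=1}^m(1-u_i)-\prod_{i=1}^m(1-u_i^{-1})\Bigr)=\pm\Phi .
$$
This proves (1) and~(3). By~(3), the sum of the $\delta_v$ over a line is orthogonal to~$H$, which gives~(4).
\smallskip

\textsl{Step 3: Two rules.}
\begin{itemize}
\item[(a)] Suppose that for every~$i$ the chords $\bs_i$ and~$\bs_i'$ occur in a common factorization, that $\bs_i$ precedes~$\bs_i'$ for some~$i$, and that $\bs_j'$ precedes~$\bs_j$ for some~$j$. Then $T(\bs)$ and $T(\bs')$ commute.
\item[(b)] If all chords but one are fixed, then $s\mapsto T(\ldots,s,\ldots)$ extends to a homomorphism $\Br_d\to G$, where a chord stands for the half-twist along it.
\end{itemize}
In the situation of~(a), we can choose the critical values so that the sums corresponding to $\bs$ and~$\bs'$ coincide. For a generic such choice no other sum has this height. The corresponding hypersurface has two nodes that can be smoothed independently, and by the observation $T(\bs)$ and $T(\bs')$ are the two local meridians. So they commute.

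For~(b), choose the polynomials in the fixed places so that their rightmost critical values lie very far to the right of their other critical values. These other values then do not interfere with any prescribed compact family of loops and homotopies in the space of pairs $(f_i,c)$ with $c$ noncritical for~$f_i$. The fundamental group of that space is~$\Br_d$.
\smallskip

\textsl{Step 4: The relations.} If $v$ and~$w$ differ in one coordinate only, then (2) follows from~(b). Suppose that they differ in at least two coordinates and are not adjacent. Then either $w-v$ has coordinates $1$ and~$-1$, or two of the corresponding sides are disjoint. Disjoint sides occur in factorizations in both orders. In either case (a) applies.

Finally, let $w-v=e_I$ with $I\subseteq\{1,\ldots,m\}$ and $|I|\ge2$. We use induction on~$|I|$. Choose $i\in I$, and let $s''$ be the third side of the triangle containing $s=s_{v_i}$ and $s'=s_{w_i}$. Let $T''$ be obtained from~$T_v$ by replacing the $i$th chord~$s$ by~$s''$. A Hurwitz move turns $(s,s')$ into $(s',s'')$, so $T''$ commutes with~$T_w$ by~(a). By~(b), the element~$T_v$ is the conjugate of~$T_{v+e_i}$ by $T''$ or its inverse. Hence the pair $(T_v,T_w)$ is conjugate to the pair $(T_{v+e_i},T_w)$, which satisfies the braid relation.
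\end{proof}

For $S\subseteq A$, we denote by~$G_S$ the subgroup generated by the $T_v$ with $v\in S$.

\section{Boxes and their complements}\label{section_boxes}

We need the following result of Janssen~\cite{Jan83}; see also~\cite{Bea86}.

\begin{theorem}[Janssen]\label{theorem_Janssen}
Let a unimodular symplectic lattice~$L$ be spanned by a set~$\Delta$ of vectors whose pairwise products are $0$ or~$\pm1$. Suppose that the intersection graph of~$\Delta$ is connected and contains an induced subgraph~$E_6$. If $L$ has a quadratic refinement~$q$ equal to~$1$ on~$\Delta$, then the transvections $t_\delta$, $\delta\in\Delta$, generate $\Sp(L,q)$. Otherwise they generate $\Sp(L)$.
\end{theorem}

The vertices $v$, $v+e_0$, $v+2e_0$, $v+e_1$, $v+2e_1$, $v+e_2$ form an induced~$E_6$ in~$A$. So the theorem describes~$\Gamma$. If there is a refinement~$q$ on~$H$ with $q(\delta_v)=1$ for all~$v$, we regard~$q$ as part of the structure of~$H$. With this convention, $\Gamma$ is the full automorphism group of~$H$ in both cases.

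Let $p_1<\cdots<p_m=p$ be the first $m$ primes greater than~$25$. For $j=1,\ldots,5$, define the \textit{box}
$$
B_j=10pj(e_1+2e_2)+\prod_{i=1}^m\{0,\ldots,p_i-2\}\subseteq A .
$$
Let $N_j$ consist of $B_j$ and its neighbours, and let $W_j\subseteq H$ be the span of the $\delta_v$ with $v\in B_j$. For $J\subseteq\{1,\ldots,5\}$, put
$$
F_J=A\setminus\bigcup_{j\in J}N_j,\qquad W_J=\sum_{j\in J}W_j .
$$
The groups $G_{B_j}$ and $G_{F_j}$ commute with each other.

Each~$N_j$ has diameter at most~$p$ in every coordinate. Since $d\ge100p$, it may be regarded as a subset of~$\Z^m$, and its intersections with lines are the same in $A$ and in~$\Z^m$. No line meets two of the sets~$N_j$. Indeed, on every line one of the functions $v_1$, $v_2$, $v_1-v_2$ is constant, and each of these functions separates the five sets. The lattices~$W_j$ are pairwise orthogonal.

\begin{lem}\label{lem_box}
The lattice~$W_j$ is unimodular with basis $\{\delta_v\}_{v\in B_j}$. The quadratic refinement~$q_j$ equal to~$1$ on this basis has Arf invariant zero. Moreover, $\rho(G_{B_j})$ is $\Sp(W_j,q_j)$, acting trivially on~$W_j^\perp$.
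\end{lem}

\begin{proof}
The Gram matrix is $\pm(S-S^T)$, where $S$ is the tensor product of the Seifert matrices of $x^{p_1},\ldots,x^{p_m}$. We have $\det S=1$. The eigenvalues of $S^{-1}S^T$ are the primitive roots of unity of order $p_1\cdots p_m$, each taken once. This order is odd and is not a prime power, so the corresponding cyclotomic polynomial takes the value~$1$ at both $1$ and~$-1$. Thus $\det(S-S^T)=\det(S+S^T)=1$. The first equality gives unimodularity. We have $q_j(x)=x^TSx \bmod 2$, and by~\cite{Lev66} its Arf invariant vanishes if and only if $\det(S+S^T)\equiv\pm1\pmod 8$. The last assertion follows from Theorem~\ref{theorem_Janssen}.
\end{proof}

Consider the surjection $\Z^A\to H$, $v\mapsto\delta_v$, and pull the intersection form back to~$\Z^A$. A \textit{line vector} is the sum of the vertices of a line.

\begin{lem}\label{lem_clear}
If the image of $x\in\Z^A$ is orthogonal to~$W_J$, then $x$ is congruent modulo line vectors to an element supported on~$F_J$.
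\end{lem}

\begin{proof}
No line meets two of the sets~$N_j$, so we can treat them one at a time. Write $B=B_j$ and $N=N_j$. Let $Q$ be the quotient of~$\Z^N$ by the restrictions of the line vectors. Pairing with the vertices of~$B$ gives a homomorphism $\pi\colon Q\to\Z^B$. It suffices to prove that $\pi$ is an isomorphism, and for this it suffices to prove that $\pi\otimes\F$ is an isomorphism for every field~$\F$.

The dual of $Q\otimes\F$ is the space of functions on~$N$ with zero sum on every line. Regard such a function as a Laurent polynomial in $\F[\Z^m]$. It is divisible by each of the pairwise non-associate primes $1-u_i$, so it has the form $\Phi\psi$. The convex hull of~$N$ is the Minkowski sum of the convex hull of~$B$ and the Newton polytope of~$\Phi$. Hence $\psi$ is supported on~$B$. By Proposition~\ref{propos_meridians}(3), the dual of $\pi\otimes\F$ is multiplication by~$\pm\Phi$. We have just shown that it is surjective, and it is clearly injective.
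\end{proof}

\begin{propos}\label{propos_far}
The vectors $\delta_v$ with $v\in F_J$ span~$W_J^\perp$, and $\rho(G_{F_J})$ is the pointwise stabilizer of~$W_J$ in~$\Gamma$.
\end{propos}

\begin{proof}
The first assertion follows from Lemma~\ref{lem_clear}. The graph~$F_J$ contains an induced~$E_6$. It is also connected. Indeed, the complement of small cubes around the sets~$N_j$ is connected. Each~$N_j$ meets every line of direction~$e_1$ in an interval, so any vertex of~$F_J$ inside a cube can leave the cube along such a line.

If $H$ carries the refinement~$q$, the second assertion now follows from Theorem~\ref{theorem_Janssen}. Suppose that it does not. Let $\tilde q$ be the quadratic refinement on~$\Z^A$ equal to~$1$ on the vertices. Then $\tilde q(x)=1$ for some~$x$ in the kernel of $\Z^A\to H$. A line is an induced cycle with $d$ vertices and $d$ edges, so $\tilde q$ vanishes on line vectors. By Lemma~\ref{lem_clear}, we may therefore take $x$ to be supported on~$F_J$. So no refinement on~$W_J^\perp$ equals~$1$ on all $\delta_v$ with $v\in F_J$, and Theorem~\ref{theorem_Janssen} gives the whole group $\Sp(W_J^\perp)$.
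\end{proof}

\section{Normal generators of the kernel}\label{section_normal}

The goal of this section is the following proposition. Its proof follows the method, used by Putman~\cite{Put07} for Torelli groups, of finding generators of a kernel from an action of the quotient group on a simply connected complex.

\begin{propos}\label{propos_normal}
The group~$K$ is the normal closure in~$G$ of the five subgroups $K\cap G_{F_j}$.
\end{propos}

Let $L$ be a unimodular symplectic lattice, with or without a quadratic refinement, and let $\Theta$ be its automorphism group. A \textit{hyperbolic plane} in~$L$ is a pair $x,y$ with $x\cdot y=1$, and with $q(x)=q(y)=0$ if there is a refinement. Let $X(L)$ be the simplicial complex whose simplices are the sets of pairwise orthogonal hyperbolic planes. By a theorem of Galatius and Randal-Williams~\cite[Theorem~3.2]{GRW18}, it is simply connected if $L$ contains six orthogonal hyperbolic planes. This holds when $L$ has rank at least~$14$. The group~$\Theta$ is transitive on the ordered simplices of each dimension, since rank and Arf invariant determine the orthogonal complement.

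Fix pairwise orthogonal hyperbolic planes $P_1,\ldots,P_5$ whose orthogonal complement has rank at least~$14$. Let $\Theta_I$ be the pointwise stabilizer of the planes $P_i$, $i\in I$. Let $w_{ij}\in\Theta$ interchange $P_i$ and~$P_j$ and fix their orthogonal complement.

\begin{lem}\label{lem_amalgam}
\textnormal{(1)} The group~$\Theta$ is generated by $\Theta_1$ and~$w_{12}$. It is also generated by $\Theta_1$ and~$\Theta_2$.

\textnormal{(2)} Any homomorphisms $\sigma_i\colon\Theta_i\to Q$, $i=1,\ldots,5$, that agree on the intersections~$\Theta_{ij}$ extend to a homomorphism $\Theta\to Q$.
\end{lem}

\begin{proof}
The first assertion of~(1) follows from the connectedness of $X(L)$. The second follows from the first, since $w_{12}=w_{23}w_{13}w_{23}$. This argument applies to the orthogonal complement of any subset of the planes as well, with an auxiliary plane in the role of~$P_3$ if necessary.

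For~(2), let $S_3=\langle w_{12},w_{23}\rangle$. The stabilizers of the vertex $\{P_1\}$, the edge $\{P_1,P_2\}$, and the triangle $\{P_1,P_2,P_3\}$ are
$$
\Theta_1,\qquad \Theta_{12}\times\langle w_{12}\rangle,\qquad \Theta_{123}\times S_3 .
$$
This flag is a strict fundamental domain for the action on the barycentric subdivision of the $2$-skeleton of $X(L)$. Hence $\Theta$ is the colimit of these three groups and their intersections~\cite[Corollary~II.12.21]{BrHa99}.

Define $\sigma$ to be $\sigma_1$ on~$\Theta_1$, and to be $\sigma_4=\sigma_5$ on $S_3\le\Theta_{45}$. The two definitions agree on~$w_{23}$. By~(1), the group $\Theta_{12}$ is generated by $\Theta_{124}$ and~$\Theta_{125}$. Using $\sigma_4$ and~$\sigma_5$ for these two subgroups, we see that $\sigma(w_{12})$ commutes with $\sigma(\Theta_{12})$. In the same way, $\sigma(S_3)$ commutes with $\sigma(\Theta_{123})$. So $\sigma$ extends to~$\Theta$.

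For $j\ne1$, choose $i\in\{2,3\}$ different from~$j$. By~(1), the group $\Theta_j$ is generated by $\Theta_{1j}$ and $w_{1i}\in\Theta_j\cap\Theta_{45}$. On these $\sigma$ agrees with~$\sigma_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_normal}]
Let $\overline G$ be the quotient of~$G$ by the normal closure in question. By Proposition~\ref{propos_far}, the map $G_{F_j}\to\overline G$ induces a homomorphism~$\tau_j$ from the pointwise stabilizer of~$W_j$ in~$\Gamma$ to~$\overline G$. By the same proposition for $J=\{i,j\}$, the maps $\tau_i$ and~$\tau_j$ agree on their common domain.

By Lemma~\ref{lem_box}, each~$W_j$ is an orthogonal sum of hyperbolic planes. Index all these planes by a set $D=D_1\sqcup\cdots\sqcup D_5$. For $I\subseteq D$, let $\Gamma_I$ be the pointwise stabilizer of the corresponding planes. The lattice~$H$ has rank at least $(d-1)^m/2$, while the five lattices~$W_j$ have total rank less than~$5p^m$. So the rank hypothesis of Lemma~\ref{lem_amalgam} is satisfied below.

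By downward induction on~$|I|$, we construct homomorphisms $\sigma_I\colon\Gamma_I\to\overline G$ compatible with restriction. If $I$ contains some~$D_j$, let $\sigma_I$ be the restriction of~$\tau_j$. Otherwise there are five indices $i_1,\ldots,i_5\notin I$, and Lemma~\ref{lem_amalgam}(2) extends the maps $\sigma_{I\cup\{i_r\}}$ to~$\Gamma_I$. For any other $i\notin I$, the extension agrees with $\sigma_{I\cup\{i\}}$, because $\Gamma_{I\cup\{i\}}$ is generated by $\Gamma_{I\cup\{i,i_1\}}$ and $\Gamma_{I\cup\{i,i_2\}}$.

Every vertex~$v$ lies in some~$F_j$. Hence $\sigma_\varnothing\colon\Gamma\to\overline G$ takes $\rho(T_v)$ to the image of~$T_v$ for every~$v$. So it is inverse to the projection $\overline G\to\Gamma$.
\end{proof}

\section{Arms}\label{section_arms}

For the rest of the paper we fix one of the boxes and write $B$, $W$, $F$ for $B_j$, $W_j$, $F_j$. Let $\alpha\in B$ be the vertex obtained from the lowest corner of~$B$ by adding~$13$ to each coordinate. Translating~$A$, we may assume that $\alpha=0$. For $r\in\Z/d$, let $|r|$ be the distance from~$r$ to~$0$. Then for each $\theta\in F$ there are indices $i,j$ with $|\theta_i-\theta_j|\ge12$.

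A \textit{level function} is one of the functions $h_{ij}(v)=v_i-v_j$, where $0\le i,j\le m$ and $i\ne j$. We represent its values by the integers $0,\ldots,d-1$. The levels of adjacent vertices differ by at most~$1$ modulo~$d$, and every level set is connected.

A level function~$h$ is \textit{suitable} for $\theta\in F$ if $|h(\theta)|\ge3$. In this case, an \textit{$h$-arm to~$\theta$} is an induced path from $\alpha$ to~$\theta$ all of whose interior vertices satisfy $0<h(v)<h(\theta)$. Such paths exist: take a shortest path through this connected set. An \textit{arm} is an $h$-arm for some suitable~$h$. Every arm has at least $12$ edges.

Two induced paths starting at~$\alpha$ are \textit{compatible} if they have no common vertices other than $\alpha$ and possibly a common end, and the subgraph induced on their vertices is a path or a cycle.

\begin{lem}\label{lem_arms}
\textnormal{(1)} Any two arms to $\theta\in F$ can be joined by a sequence of arms to~$\theta$ in which consecutive terms are compatible.

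\textnormal{(2)} For any distinct $\theta,\theta'\in F$, there are compatible arms to $\theta$ and to~$\theta'$.
\end{lem}

\begin{proof}
(1) Any $h_{ij}$-arm and any $h_{ji}$-arm to~$\theta$ are compatible, since their interiors lie in the two intervals of levels separated by the levels of $\alpha$ and~$\theta$. So all arms associated with a given suitable pair $\{i,j\}$ can be joined.

Suppose that $h_{ij}$ and~$h_{kj}$ are both suitable and $i\ne k$. The vertices with $0<h_{ij}(v)<h_{ij}(\theta)$ and $0<h_{kj}(v)<h_{kj}(\theta)$ form a connected set. It contains the neighbour $e_i+e_k$ of~$\alpha$ and the neighbour $\theta-e_i-e_k$ of~$\theta$. A shortest path through it is an arm for both functions. So the arms for two suitable pairs with a common index can be joined.

Now fix a pair $\{i,j\}$ with $|\theta_i-\theta_j|\ge12$. For any suitable pair $\{k,l\}$, one of the pairs $\{k,i\}$ and $\{k,j\}$ is suitable, and it meets both $\{i,j\}$ and $\{k,l\}$. This proves~(1).
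\smallskip

(2) We first find a function suitable for both vertices. Choose pairs with $|\theta_i-\theta_j|\ge12$ and $|\theta'_k-\theta'_l|\ge12$. If neither pair is suitable for both, then $|\theta'_i-\theta'_j|\le2$ and $|\theta_k-\theta_l|\le2$. Interchanging $i$ and~$j$ if necessary, we have $|\theta_i-\theta_k|\ge6$, and hence $|\theta_i-\theta_l|\ge4$. One of the numbers $|\theta'_i-\theta'_k|$ and $|\theta'_i-\theta'_l|$ is at least~$6$, and the corresponding pair is suitable for both.

Let $h$ be suitable for both. Interchanging $\theta$ and~$\theta'$ if necessary, assume that $h(\theta)\le h(\theta')$. If the inequality is strict, then any $h$-arm to~$\theta$ is compatible with any $(-h)$-arm to~$\theta'$.

Suppose that $h(\theta)=h(\theta')=r$. The neighbours of~$\theta$ at level $r-1$ form a translate of the cube $\{0,1\}^{m-1}$ in that level set. The neighbours of~$\theta'$ form a different translate. So $\theta$ has a neighbour~$w$ at level $r-1$ that is not adjacent to~$\theta'$. Take a shortest path from $\alpha$ to~$w$ whose interior lies at levels $1,\ldots,r-2$, and extend it to~$\theta$. This is an $h$-arm to~$\theta$ with no interior vertex adjacent to~$\theta'$. In the same way we construct a $(-h)$-arm to~$\theta'$ with no interior vertex adjacent to~$\theta$. These two arms are compatible.
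\end{proof}

\section{Pushes and splittings}\label{section_pushes}

Put $a=\delta_\alpha$, fix a field~$\F$, and put $M=H_1(K;\F)$. In this section we prove the following proposition.

\begin{propos}\label{propos_push}
For all $\kappa\in K\cap G_F$ and $y\in W^\perp$, the operator $E(a,2y)$ is algebraic on $[\kappa]\in M$.
\end{propos}

Let $Z\le G$ be the group of elements~$g$ that commute with~$T_\alpha$ and satisfy $\rho(g)=E(a,u)t_a^k$ for some $u\in a^\perp$ and $k\in\Z$. By~\eqref{eq_E}, the assignment $g\mapsto u$ is a homomorphism $\lambda\colon Z\to a^\perp/\Z a$, with kernel $(Z\cap K)\times\langle T_\alpha\rangle$. Put $\Lambda=\lambda(Z)$. The group~$G_F$ commutes with~$T_\alpha$ and fixes~$a$. Hence it normalizes~$Z$, and $\lambda(gXg^{-1})=\rho(g)\lambda(X)$ for $g\in G_F$ and $X\in Z$.

\subsection{Pushes along a path}
Let $c$ be an induced path containing~$\alpha$ and having $r-1\ge6$ vertices. By Proposition~\ref{propos_meridians}(2), we have a homomorphism $\Br_r\to G$ taking the standard generators~$\sigma_v$, $v\in c$, to the~$T_v$.

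Let $L$ be the free abelian group on the vertices of~$c$, with its intersection form. Whenever $L$ maps isometrically to a lattice with a skew form, $\Br_r$ acts on that lattice by transvections. A braid~$b$ acts by $z\mapsto z+V_b(z\cdot{-})$, where $V_b\colon L^*\to L$ is a linear map depending only on~$b$. The unreduced Burau representation at $t=-1$ is the case of a lattice that contains~$L$ and realizes every linear functional on~$L$. So $V_b=0$ exactly when $b\in\BI_r$. In particular, $\BI_r$ maps into~$K$.

Call $b\in\Br_r$ a \textit{push} if it commutes with~$\sigma_\alpha$ and $V_b$ is given by the formula for $E(\alpha,u)t_\alpha^k$, with $u\in L$ orthogonal to~$\alpha$. The pushes form a group. We denote its image in~$G$ by~$P_c$, and the image of its intersection with~$\BI_r$ by~$R_c$. These groups have the following properties.
\begin{itemize}
\item[(P1)] We have $P_c\le Z$. The subgroup $R_c\le K$ is normal in~$P_c$, and $[P_c,P_c]\le R_c\langle T_\alpha\rangle$.
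\item[(P2)] The classes of the elements of~$R_c$ span a finite-dimensional subspace of~$M$.
\item[(P3)] If $c'$ is a subpath of~$c$ containing~$\alpha$, then $P_{c'}\le P_c$. If $v\in c$ is not adjacent to~$\alpha$, then $T_v$ normalizes~$P_c$.
\item[(P4)] If $v\in c$ is neither equal nor adjacent to~$\alpha$, then $P_c$ contains an element~$X_v$ with $\lambda(X_v)=\pm2\delta_v$. It depends only on the part of~$c$ between $\alpha$ and~$v$.
\end{itemize}
Properties (P1) and~(P3) follow from the definition and~\eqref{eq_E}, and (P2) follows from Theorem~\ref{theorem_LW}. For~(P4), use the part of~$c$ between $\alpha$ and~$v$ to choose a half-twist~$\sigma$ whose arc joins the arcs of $\sigma_\alpha$ and~$\sigma_v$ into a chain of three arcs. The braid $(\sigma_\alpha\sigma\sigma_v)^4$ commutes with all three half-twists. By the chain relation~\cite[Section~4.4]{FaMa12}, it acts as $t_{\alpha\pm v}^2$. So $(\sigma_\alpha\sigma\sigma_v)^4\sigma_v^{-2}$ is a push with $u=\pm2v$, and we let $X_v$ be its image.

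By (P4) and Proposition~\ref{propos_far}, the group~$\Lambda$ contains $2W^\perp$, which we identify with its image in $a^\perp/\Z a$.

\subsection{Localization}
Suppose that Proposition~\ref{propos_push} fails for some $\kappa$ and~$y$. Let $M^a\subseteq M$ be the subspace fixed by~$t_a$. The group~$Z$ acts on~$M^a$ through~$\Lambda$, and the classes of all elements of $Z\cap K$ lie in~$M^a$. In particular, $[\kappa]\in M^a$.

By assumption, the annihilator of~$[\kappa]$ in $\F[\Lambda]$ contains no nonzero polynomial in the element $2y\in\Lambda$. So it is contained in a prime ideal~$\fp$ with the same property. Let $M_\fp$ be the localization of~$M^a$ at~$\fp$. Then
\begin{equation}\label{eq_nonzero}
[\kappa]\ne0\quad\text{in }M_\fp .
\end{equation}

Call $u\in\Lambda$ \textit{active} if its image in $\F[\Lambda]/\fp$ is transcendental over~$\F$. Then every nonzero polynomial in~$u$ acts invertibly on~$M_\fp$. The inactive elements form a subgroup with torsion-free quotient, and $2y$ is active. We call $X\in Z$ active if $\lambda(X)$ is active.

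The homomorphism $\ker\lambda\to M_\fp$ that takes $\kappa'T_\alpha^k$ to~$[\kappa']$, for $\kappa'\in Z\cap K$, is $Z$-equivariant. Pushing out along it, we obtain an extension
$$
1\longrightarrow M_\fp\longrightarrow\CE\longrightarrow\Lambda\longrightarrow1
$$
and a homomorphism $Z\to\CE$. A \textit{splitting} is a subgroup of~$\CE$ that maps isomorphically onto~$\Lambda$.

If $X\in Z$ is active, then $\lambda(X)-1$ is invertible on~$M_\fp$. So each coset of~$M_\fp$ in~$\CE$ contains exactly one element commuting with the image of~$X$. Hence the centralizer $C(X)$ of this image is a splitting. Splittings are abelian, so $C(X)=C(X')$ whenever the images of two active elements $X$ and~$X'$ commute.

\begin{lem}\label{lem_chain}
Let $c$ be a path as above, and let $g\in G$ commute with~$T_\alpha$ and fix~$a$. Then all active elements of $gP_cg^{-1}$ define the same splitting.
\end{lem}

\begin{proof}
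Let $X\in gP_cg^{-1}$ be active. By (P1) and~(P2), the classes of the elements of $gR_cg^{-1}$ span a finite-dimensional subspace of~$M^a$ that is invariant under~$X$. It is killed by a nonzero polynomial in $\lambda(X)$, so it vanishes in~$M_\fp$. By~(P1), the image of $gP_cg^{-1}$ in~$\CE$ is abelian.
\end{proof}

If $gP_cg^{-1}$ contains an active element, we denote the resulting splitting by $C(g,c)$. By~(P3), it does not change when $c$ is extended to a longer induced path.

\subsection{All splittings coincide}
For $g\in G_F$, call a vertex $\theta\in F$ \textit{$g$-active} if $2\rho(g)\delta_\theta$ is active. The vectors $\rho(g)\delta_\theta$ span~$W^\perp$, so $g$-active vertices exist. By~(P4), the splitting $C(g,c)$ is defined for every induced path~$c$ from~$\alpha$ to a $g$-active vertex.

\begin{lem}\label{lem_compatible}
Let $c$ and~$c'$ be compatible paths from~$\alpha$ to $g$-active vertices $\theta$ and~$\theta'$. Then $C(g,c)=C(g,c')$.
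\end{lem}

\begin{proof}
If the vertices of $c$ and~$c'$ induce a path, then that path extends both of them and we are done. So suppose that they induce a cycle. If $\theta\ne\theta'$, we extend~$c$ by the vertex~$\theta'$. Thus we may assume that $\theta=\theta'$.

Let $w\in c$ and $w'\in c'$ be the neighbours of~$\theta$, and let $c''$ be the induced path obtained by deleting~$\theta$ from the cycle. For $k\in\Z$, put $g_k=gT_\theta^k$, and consider the elements
$$
X=g_kX_wg_k^{-1},\qquad X'=g_kX_{w'}g_k^{-1}.
$$
We have $\lambda(X)=\pm2\rho(g)(\delta_w\pm k\delta_\theta)$. Since $\theta$ is $g$-active, $X$ is active for all but at most one value of~$k$. The same is true of~$X'$. Choose~$k$ for which both are active.

By~(P3), the element~$T_\theta$ normalizes both $P_c$ and~$P_{c'}$. So $X\in gP_cg^{-1}$ and $X'\in gP_{c'}g^{-1}$. On the other hand, both elements lie in $g_kP_{c''}g_k^{-1}$. By Lemma~\ref{lem_chain},
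\[
C(g,c)=C(X)=C(X')=C(g,c').\qedhere
\]
\end{proof}

Lemmas~\ref{lem_arms} and~\ref{lem_compatible} show that $C(g,c)$ is the same for all arms~$c$ to $g$-active vertices. We denote this splitting by $C_g$.

\begin{lem}\label{lem_constant}
We have $C_g=C_1$ for all $g\in G_F$.
\end{lem}

\begin{proof}
It suffices to prove that $C_g=C_{gT_\eta}$ for all $g\in G_F$ and $\eta\in F$.

Suppose that $\eta$ is $g$-active. Then it is also $gT_\eta$-active. For an arm~$c$ to~$\eta$, the element~$T_\eta$ normalizes~$P_c$, so $C(g,c)=C(gT_\eta,c)$.

Suppose that $\eta$ is not $g$-active, and choose a $g$-active vertex~$\theta$. Since $\rho(T_\eta)\delta_\theta-\delta_\theta$ is a multiple of~$\delta_\eta$, the vertex~$\theta$ is also $gT_\eta$-active. By Lemma~\ref{lem_arms}(2), there is an arm~$c$ to~$\theta$ that does not contain~$\eta$ and has no neighbour of~$\eta$ other than possibly~$\theta$. Let $\hat c=c$ if $\eta$ and~$\theta$ are not adjacent, and let $\hat c$ be the extension of~$c$ by~$\eta$ if they are. In both cases $T_\eta$ normalizes~$P_{\hat c}$. Hence
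\[
C_g=C(g,\hat c)=C(gT_\eta,\hat c)=C_{gT_\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_push}]
Let $c$ be an arm to a $1$-active vertex~$\theta$, and put $X=X_\theta\in P_c$. Since $\rho(\kappa)=1$, the vertex~$\theta$ is also $\kappa$-active. By Lemma~\ref{lem_constant}, the images of $X$ and $\kappa X\kappa^{-1}$ in~$\CE$ lie in the same splitting. They have the same image in~$\Lambda$, so they are equal. This means that $(\lambda(X)-1)[\kappa]=0$ in~$M_\fp$. As $X$ is active, we get $[\kappa]=0$ in~$M_\fp$, contrary to~\eqref{eq_nonzero}.
\end{proof}

\section{End of the proof of Theorem~\ref{thm_lf}}\label{section_end}

The last ingredient is the simplest case of the Bernstein inequality for quantum tori; cf.~\cite{McPe88}.

\begin{lem}\label{lem_Heisenberg}
Let $X$ and~$Y$ be invertible operators on a vector space over~$\F$ whose commutator~$\omega$ commutes with both of them. If $X$ and~$Y$ are algebraic on a vector~$\mu$, then so is~$\omega$.
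\end{lem}

\begin{proof}
Suppose not. Then $\mu$ remains nonzero when we extend scalars from $\F[\omega^{\pm1}]$ to an algebraic closure of the rational function field $\F(\omega)$. It lies in the sum of the generalized eigenspaces of~$X$ with eigenvalues in~$\overline\F^{\times}$. So $Y^k\mu$ lies in the sum of those with eigenvalues in $\omega^{\pm k}\overline\F^{\times}$, the sign being independent of~$k$. These cosets are pairwise disjoint. Hence the vectors $Y^k\mu$ are linearly independent, which contradicts the hypothesis on~$Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_lf}]
By Proposition~\ref{propos_normal}, the space~$M$ is spanned by the $\Gamma$-translates of the classes $[\kappa]$ with $\kappa\in K\cap G_{F_j}$, $j=1,\ldots,5$. The set of operators $t_x^8$ is invariant under conjugation. So it suffices to show that each of them is algebraic on $\mu=[\kappa]$, where $\kappa\in K\cap G_F$ and $F$ is any one of the sets~$F_j$.

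Write $x=x'+y$ with $x'\in W$ and $y\in W^\perp$. The group~$G_B$ commutes with~$\kappa$, so $\mu$ is fixed by $\rho(G_B)$. By Lemma~\ref{lem_box}, this group is $\Sp(W,q_j)$, and it acts trivially on~$W^\perp$. It is transitive on the set~$\Omega$ of primitive vectors $b\in W$ with $q_j(b)=1$. Since $a\in\Omega$, Proposition~\ref{propos_push} shows that
\begin{equation}\label{eq_alg}
E(b,2y)\text{ is algebraic on }\mu\text{ for all }b\in\Omega .
\end{equation}

Choose $b\in\Omega$ with $a\cdot b=1$. By~\eqref{eq_E}, the commutator of $E(a,2y)$ and $E(b,2y)$ is $t_y^{\pm8}$, and it commutes with both. So $t_y^8$ is algebraic on~$\mu$ by Lemma~\ref{lem_Heisenberg}.

Next, choose a unimodular rank~$2$ sublattice of~$W$ containing~$x'$, and choose $b'\in\Omega$ orthogonal to it. Then $b'+2x'\in\Omega$. By~\eqref{eq_E},
$$
t_x^8=t_{x'}^8\;t_y^8\;E(b'+2x',2y)^2\;E(b',2y)^{-2}.
$$
The four factors commute, since $x'$, $y$, and~$b'$ are pairwise orthogonal. The first factor lies in $\rho(G_B)$ and so fixes~$\mu$. The second is algebraic on~$\mu$ by the previous paragraph, and the last two are algebraic on~$\mu$ by~\eqref{eq_alg}. Hence $\mu$ generates a finite-dimensional module over the abelian group that they generate. Therefore $t_x^8$ is algebraic on~$\mu$.
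\end{proof}

This completes the proof of Theorem~\ref{thm_main}.

\end{document}
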